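\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.19in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\ang}{ang}

\begin{document}
\title{A non-lifting theorem for infinite-type surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that filling in the planar ends of a surface of large or infinite genus induces a map of mapping class groups with no section over any finite index subgroup. In particular, one cannot continuously remove a Cantor set from the fibers of the universal surface bundle, even after passing to a finite cover. More generally, with finitely many exceptions, the mapping class group of a surface can be virtually realized on some nonempty subset if and only if the surface has an isolated planar end. In large genus this contains the theorems of Morita, Markovi\'c and Chen--Salter as special cases.
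\end{abstract}
\maketitle

\section{Introduction}
Bundles of infinite-type surfaces are tied to the classical theory of surface bundles by compactification. Filling in the planar ends of a surface $\Sigma$ gives a surface $\widehat\Sigma$ and a homomorphism of mapping class groups
\[
\kappa:\Map(\Sigma)\longrightarrow\Map(\widehat\Sigma).
\]
The basic example is $\Sigma=S_g\setminus\mathcal C$, the complement of a Cantor set in the closed surface of genus $g$. Bustamante, Jim\'enez Rolland and Morales use $\kappa$ to define MMM classes for such fibers, and they prove that these classes satisfy no relations in the stable range \cite[Theorem B]{BJM}. Thus the stable rational characteristic classes behave as if $\kappa$ had a section. Our first result says that it has none.

\begin{theoremalpha}\label{thm:kappa}
Let $\Sigma$ be a surface of genus $g\in[563,\infty]$ with at least one planar end. Then $\kappa$ has no section over any finite index subgroup of $\Map(\widehat\Sigma)$.
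\end{theoremalpha}

Since $\Map(S_g)$ is the fundamental group of a closed $4$-manifold, there is for every $g\geq 563$ an $S_g$-bundle over a closed $4$-manifold which, over no finite cover of the base, is the fiberwise compactification of a bundle of noncompact surfaces.

Theorem \ref{thm:kappa} is one case of a more general lifting problem. For an arbitrary subset $E$ of a surface $S$, let $\Map(S;E)$ be the group of homeomorphisms of $S$ preserving $E$, modulo isotopies that are stationary on $E$. We say that $\Gamma\leq\Map(S)$ is \emph{realized on $E$} if the forgetful map
\[
\Map(S;E)\longrightarrow\Map(S)
\]
has a section over $\Gamma$. When $E$ is a point, this is a splitting of the Birman exact sequence. When $E=S$, it is a Nielsen realization by homeomorphisms. We decide, for all but finitely many surfaces, whether there is any set $E$ that works.

\begin{theoremalpha}\label{thm:classification}
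Let $S$ be a surface of finite or infinite type with nonabelian fundamental group, other than a closed surface of genus less than $563$. The following are equivalent.
\begin{enumerate}
\item Some finite index subgroup of $\Map(S)$ is realized on a nonempty subset of $S$.
\item The group $\Map(S)$ is realized on a nonempty closed totally disconnected subset of $S$.
\item The surface $S$ has an isolated planar end.
\end{enumerate}
\end{theoremalpha}

For closed surfaces much smaller subgroups are already obstructed. Call $\Gamma\leq \Map(S)$ \emph{ample} if it contains a nonzero power of the Dehn twist about each separating curve. Finite index subgroups of $\Map(S)$, of the Torelli group and of the Johnson kernel are ample.

\begin{theoremalpha}\label{thm:closed}
If $g\geq 563$, then no ample subgroup of $\Map(S_g)$ is realized on a nonempty subset of $S_g$.
\end{theoremalpha}

When $E=S$, isolated planar ends do not affect the argument. This answers the question, raised after \cite[Theorem E]{BJM}, of whether the non-lifting theorem proved there holds for homeomorphisms.

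\begin{theoremalpha}\label{thm:homeo}
For every infinite-type surface $S$, no ample subgroup of $\Map(S)$ lifts to $\Homeo(S)$. In particular, $\Homeo_\ast(S)\to\Map_\ast(S)$ has no section over any finite index subgroup.
\end{theoremalpha}

We make a few comments on these statements.

\subsection{Finite sets and small genus}
For finite $E$ and finite index subgroups of the Torelli group, Theorem \ref{thm:closed} is due to Chen and Salter, for all $g\geq4$ \cite[Theorems A and B]{CS21}. For infinite-type surfaces, \cite[Appendix A]{BJM} obstructs the splitting of the Birman sequence by means of noncyclic finite subgroups. Theorem \ref{thm:classification} shows that it does not even split virtually when there is no isolated planar end.

Some lower bound on the genus is necessary, because $\Map(S_2)$ is realized on the six Weierstrass points. We have not optimized the constant $563$, and we leave the closed surfaces of genus $3\leq g\leq 562$ open.

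\subsection{Relation with other work}
Morita \cite{Mor} proved that in large genus no finite index subgroup of $\Map(S_g)$ lifts to diffeomorphisms. Markovi\'c \cite{Mar} proved that the whole group does not lift to homeomorphisms; see also \cite{MS,CS22}. Chen and Markovi\'c \cite{CM} treat the Torelli group in the area-preserving setting, and Chen and He \cite{CH} treat certain big mapping class groups. These works start from an action on the surface, while \cite{CS21} starts from a finite orbit. A realization on a Cantor set provides neither, and it need not preserve a measure.

One of our tools is global shadowing for pseudo-Anosov maps, due to Handel \cite{Han} and Fathi \cite{Fat}. The idea of using shadowing on subsurfaces in lifting problems comes from \cite{Mar}, and the version with values in a pair of trees appears in \cite[Section 6]{CM}.

\subsection{Idea of the proof}
Shadowing gives a canonical meaning to the statement that a point of $E$ lies on a given side of a subsurface. The obstruction is Proposition \ref{prop:three}: three commuting mapping classes cannot move one point across three subsurfaces independently. The orbit of such a point would contain the vertices of a cube, and the winding numbers of its four diagonals would violate a parity condition of Borsuk--Ulam type. The rest of the proof is combinatorial. It shows that every point of $E$ can be moved in three independent ways, unless it escapes into an isolated planar end.

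\subsection{Notation}
Surfaces are connected, oriented and without boundary, and homeomorphisms preserve the orientation. Subsurfaces may have boundary. A \emph{lift} of a connected subsurface is a component of its preimage in the universal cover. The Dehn twist about $c$ is written $T_c$.

\subsection{Organization of the paper}
Section \ref{sec:background} fixes the setting, and Section \ref{sec:shadowing} develops shadowing on a subset. The obstruction is proved in Section \ref{sec:obstruction}, and Section \ref{sec:necklaces} produces the configuration to which it applies. Section \ref{sec:proofs} deduces the four theorems. In Appendix \ref{sec:appendix} we construct realizations near isolated planar ends.

\section{Background}\label{sec:background}
Give $S$ a complete hyperbolic metric of the first kind, and identify its universal cover with the open unit disk $\D\subset\mathbb C$. Every lift of a homeomorphism of $S$ extends to a homeomorphism of $\overline\D$; for infinite-type surfaces see \cite[Section 3]{CC15}.

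Throughout Sections \ref{sec:background}--\ref{sec:necklaces} we assume that $\Gamma\leq\Map(S)$ is ample, that $E\neq\varnothing$, and that $s:\Gamma\to\Map(S;E)$ is a section. The preimage of $E$ in $\D$ is denoted by $\wt E$.

\subsection{The action on $\wt E$}
We say that a homeomorphism $f$ of $S$ is \emph{in $\Gamma$} if its class is. Choose a representative of each element of $s(\Gamma)$. Given $f$ in $\Gamma$ and a lift $\tilde f$, let $\hat f$ be the lift of the representative of $s([f])$ that induces the same automorphism of the deck group as $\tilde f$. It is unique because the deck group has trivial center. Since $s$ is a homomorphism,
\begin{equation}\label{eq:action}
\hat f\hat g\ \text{ and }\ \widehat{fg}\ \text{ are isotopic relative to }\wt E,
\end{equation}
where $fg$ is given the lift $\tilde f\tilde g$. In particular they agree on $\wt E$.

\subsection{Walls}
A \emph{wall} is a pair $(Z,f)$, where $Z\subset S$ is a compact connected incompressible subsurface, and $f$ is a homeomorphism in $\Gamma$ that is supported in $Z$ and whose class is pseudo-Anosov on $Z$. We take $f$ to preserve its two invariant measured laminations, up to scaling the measures by $\Lambda^{\pm1}$ with $\Lambda>1$. These laminations lie in the interior of $Z$, and an ambient isotopy makes them both geodesic; see \cite{CB,FLP}. We often omit $f$ from the notation.

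A subsurface $Z$ as above supports a wall as soon as it contains an essential nonperipheral curve $c$ that separates $S$. Indeed, some image $c'$ of $c$ under a mapping class of $Z$ fills $Z$ together with $c$. For a suitable $N>0$ the class $T_c^NT_{c'}^{-N}$ lies in $\Gamma$, and it is pseudo-Anosov by Thurston's construction \cite[Section 14.1]{FM}.

The full preimages of the two laminations define continuous pseudometrics $d^\pm$ on $\D$, by minimizing the transverse measure of paths. We label them so that every lift $\tilde f$ multiplies $d^\pm$ by $\Lambda^{\pm1}$. Let $\mathcal T^\pm$ be the completions of the associated metric spaces; they are $\R$-trees. We use the same symbols for points and subsets of $\D$ and for their images in $\mathcal T^\pm$.

A \emph{side} of a lift $\wt Z$ is the closure of a component of $\D\setminus\wt Z$. We need three facts.

\begin{enumerate}
\item[(W1)] \emph{There is $\delta>0$ such that any two distinct sides $H,H'$ of a lift of $Z$ satisfy $d^\pm(H,H')>0$ and $d^+(H,H')+d^-(H,H')\geq\delta$.}

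These numbers are the intersection numbers of an essential arc of $Z$ with two filling laminations. Their sum is at least the length of the shortest saddle connection in the flat structure of $f$.

\item[(W2)] \emph{For every $h$ in $\Gamma$, the map $\tilde h^{-1}\hat h$ moves points a bounded $d^\pm$-distance, and so does $\hat h\tilde h^{-1}$.}

Each map is obtained by lifting an isotopy of $S$ that starts at the identity. Its displacement function is continuous and descends to $S$. It vanishes outside the compact set of points whose tracks meet $Z$.

\item[(W3)] \emph{For a side $H$, the set $N_r(H)=\{y\in\D: d^+(y,H)\leq r\}$ is connected and has contractible closure in $\overline\D$. If $d^+(H,H')>2r$, then $N_r(H)$ and $N_r(H')$ have disjoint closures in $\overline\D$.}

We may assume that the laminations are geodesic. Geodesic segments then map monotonically to $\mathcal T^+$, so $N_r(H)$, being the preimage of a subtree, is convex. Two convex sets with a common ideal point are at hyperbolic distance zero. They are then at $d^+$-distance zero, since the lamination is compact and its measure has no atoms.
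\end{enumerate}

\section{Shadowing on a subset}\label{sec:shadowing}
\subsection{The shadowing maps}
Let $(Z,f)$ be a wall. By (W2), consecutive terms of the sequence $\tilde f^{-n}\hat f^n(x)$ are at $d^+$-distance $O(\Lambda^{-n})$, uniformly in $x$. The same holds for $f^{-1}$ and $d^-$. We obtain continuous maps
\[
\pi^\pm:\D\to \mathcal T^\pm,\qquad \pi^\pm(x)=\lim_{n\to\infty}\tilde f^{\mp n}\hat f^{\pm n}(x).
\]
They do not depend on the lift $\tilde f$, and they commute with deck transformations. Moreover $\pi^\pm\hat f=\tilde f\pi^\pm$, and $d^\pm(\pi^\pm(x),x)$ is bounded.

\begin{lem}\label{lem:natural}
Let $h$ be in $\Gamma$, and let $\pi_h^\pm$ be the shadowing maps of the wall $(hZ,hfh^{-1})$, with the transported laminations. Then $\pi_h^\pm\hat h=\tilde h\pi^\pm$ on $\wt E$.
\end{lem}
\begin{proof}
Put $\rho=\tilde h^{-1}\pi_h^+\hat h$. By (W2), $d^+(\rho,\pi^+)$ is bounded, and by \eqref{eq:action} we have $\rho\hat f=\tilde f\rho$ on $\wt E$. For $x\in\wt E$ it follows that
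\[
d^+(\rho x,\pi^+x)=\Lambda^{-n}d^+(\rho\hat f^nx,\pi^+\hat f^nx)\longrightarrow0 .
\]
For $\pi^-$ use $f^{-1}$.
\end{proof}

Call a family of pairwise disjoint walls \emph{admissible} if it is finite, or if it is locally finite and $\Gamma$ has finite index in $\Map(S)$.

\begin{lem}\label{lem:simultaneous}
Let $\{(Z_k,f_k)\}$ be admissible, and choose signs $\epsilon_k$ and numbers $\eta_k>0$. For every $x\in\wt E$ there is a single point $y\in\D$ such that $d_k^{\epsilon_k}(\pi_k^{\epsilon_k}(x),y)<\eta_k$ for all $k$.
\end{lem}
\begin{proof}
Let $C_k$ bound the displacement of $\pi_k^{\epsilon_k}$, and choose $m_k>0$ with $C_k\Lambda_k^{-m_k}<\eta_k$. After multiplying all $m_k$ by one positive integer, the homeomorphism $F=\prod_kf_k^{\epsilon_km_k}$ is in $\Gamma$. It commutes with each $f_k$ and preserves its laminations, so $\pi_k^{\epsilon_k}\hat F=\tilde F\pi_k^{\epsilon_k}$ on $\wt E$ by Lemma \ref{lem:natural}. Since $\tilde F$ multiplies $d_k^{\epsilon_k}$ by $\Lambda_k^{m_k}$, the point $y=\tilde F^{-1}\hat F(x)$ works.
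\end{proof}

\subsection{The side on which a point lies}
For a side $H$ of a lift $\wt Z$ of a wall, define
\[
X(H)=\{x\in\wt E:\ d^+(\pi^+(x),H)=d^-(\pi^-(x),H)=0\}.
\]
By (W1), distinct sides of $\wt Z$ give disjoint sets. Lemma \ref{lem:natural} shows that
\begin{equation}\label{eq:equivariant}
\hat h\,X(H)=X(\tilde hH)
\end{equation}
for $h$ in $\Gamma$, where the right-hand side refers to the wall $(hZ,hfh^{-1})$. In particular, $X(H)$ is unchanged by an isotopy of the wall.

When a point $x\in\wt E$ has been fixed, we say that $\wt Z$ \emph{points to} $H$ if $x\in X(H)$. A lift points to at most one of its sides, and possibly to none.

\begin{lem}\label{lem:consistent}
Let $\wt Z,\wt Z'$ be lifts of disjoint walls. Then at least one of them points to the side that contains the other.
\end{lem}
\begin{proof}
Let $H\supset\wt Z'$ and $H'\supset\wt Z$ be these sides, so that $H\cup H'=\D$. If $x\notin X(H)\cup X(H')$, then Lemma \ref{lem:simultaneous}, applied with suitable signs, gives a point $y$ outside both $H$ and $H'$.
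\end{proof}

\begin{lem}\label{lem:ray}
Let $\wt Z_1,\wt Z_2,\ldots$ be lifts of members of an admissible family. Suppose that $\wt Z_k$ has distinct sides $H_k^-,H_k^+$ with $\wt Z_{k+1}\subset H_k^+$ and $\wt Z_k\subset H_{k+1}^-$. Then some $\wt Z_k$ does not point to $H_k^+$.
\end{lem}
\begin{proof}
Suppose otherwise. By local finiteness, the sides $H_k^-$ form an increasing exhaustion of $\D$. If one wall occurs infinitely often, then for its pseudometrics (W1) gives $d^+(x,H_k^+)+d^-(x,H_k^+)\to\infty$. This is impossible, since $\pi^\pm(x)$ is at finite distance from $x$.

Otherwise we pass to a subsequence in which the walls are distinct. Lemma \ref{lem:simultaneous} with $\epsilon_k=+$ and $\eta_k=d_k^+(H_k^-,H_k^+)$ then gives a point that lies in no $H_k^-$, which is again impossible.
\end{proof}

\section{A winding number obstruction}\label{sec:obstruction}
For distinct $x,y\in\overline\D$ put $\ang(x,y)=\frac1{2\pi}\arg(y-x)\in\R/\Z$. A homeomorphism $h$ of $\D$ acts trivially on the fundamental group of the space of ordered pairs of distinct points. So there is a continuous real function $w_h$ on this space, unique up to an additive integer, with
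\[
\ang(hx,hy)\equiv\ang(x,y)+w_h(x,y)\pmod 1 .
\]
The difference $w_h(x,y)-w_h(y,x)$ is an antisymmetric constant, so $w_h$ is symmetric. If $h$ and $h'$ are isotopic relative to $\wt E$, then following the isotopy shows that $w_h-w_{h'}$ is constant on pairs in $\wt E$.

We say that $\tilde\phi$ \emph{fixes} a lift $\wt Z$ of a wall if $\tilde\phi$ is the identity on $\wt Z$ and lifts a homeomorphism $\phi$ in $\Gamma$. In this case $\tilde\phi$ preserves $d^\pm$ and every side of $\wt Z$. By \eqref{eq:equivariant}, $\hat\phi$ preserves each of the corresponding sets $X(H)$. The next lemma says that a wall determines a real-valued angle between points on different sides of it.

\begin{lem}\label{lem:angle}
Let $H^0,H^1$ be distinct sides of $\wt Z$, and let $\Phi$ be a finite set of maps that fix $\wt Z$. There are disjoint compact sets $P^0\supset X(H^0)$ and $P^1\supset X(H^1)$ in $\overline\D$, and a continuous lift $\theta:P^0\times P^1\to\R$ of $\ang$, such that for each $\tilde\phi\in\Phi$ the function
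\[
\theta(\hat\phi x,\hat\phi y)-\theta(x,y)-w_{\hat\phi}(x,y)
\]
is constant on $X(H^0)\times X(H^1)$.
\end{lem}
\begin{proof}
Choose a lift $\tilde f$ preserving $\wt Z$. It commutes with each $\tilde\phi\in\Phi$, because the commutator is a deck transformation with a fixed point. Let $C$ bound $d^+(\pi^+y,y)$ and all the distances $d^+(\hat\phi y,\tilde\phi y)$. Take $n$ with $\Lambda^nd^+(H^0,H^1)>4C$, and set
\[
Q_r^i=\hat f^{-n}\big(N_r(\tilde f^nH^i)\big),\qquad i=0,1 .
\]
From $\pi^+\hat f^n=\tilde f^n\pi^+$ we get $X(H^i)\subset Q_C^i$. Let $P^i$ be the closure of $Q_{2C}^i$ in $\overline\D$. By (W3), $P^0$ and $P^1$ are disjoint and contractible, so a lift $\theta$ exists.

Since $\tilde\phi$ preserves the sides $\tilde f^nH^i$, the homeomorphism $\psi=\hat f^{-n}\hat\phi\hat f^n$ maps $Q^i_C$ into $Q^i_{2C}$. The function $\theta(\psi x,\psi y)-\theta(x,y)-w_\psi(x,y)$ is continuous and integer-valued on the connected set $Q_C^0\times Q_C^1$, and is therefore constant there. Finally, $\psi$ is isotopic to $\hat\phi$ relative to $\wt E$ by \eqref{eq:action}.
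\end{proof}

\begin{prop}\label{prop:three}
For $i=1,2,3$, let $H_i^0,H_i^1$ be distinct sides of a lift $\wt Z_i$ of a wall. Let $\tilde\phi_1,\tilde\phi_2,\tilde\phi_3$ be commuting maps such that $\tilde\phi_j$ fixes $\wt Z_i$ whenever $j\neq i$. Then there is no $x\in\wt E$ such that, for each $i$,
\[
x\in X(H_i^0)\qquad\text{and}\qquad\hat\phi_i^{\,n}(x)\in X(H_i^1)\ \text{ for all }n\geq1 .
\]
\end{prop}
\begin{proof}
Suppose that $x$ exists, and write $X_i^a=X(H_i^a)$. Apply Lemma \ref{lem:angle} to $\wt Z_i$ and $\{\tilde\phi_j:j\neq i\}$ to obtain $P_i^0,P_i^1$ and $\theta_i$. Extend $\theta_i$ to $P_i^1\times P_i^0$ by
\begin{equation}\label{eq:flip}
\theta_i(z,y)=\theta_i(y,z)+\tfrac12\qquad(y\in P_i^0,\ z\in P_i^1).
\end{equation}
This is still a lift of $\ang$. Since $w_{\hat\phi_j}$ is symmetric, the conclusion of Lemma \ref{lem:angle} also holds on $X_i^1\times X_i^0$.

Let $\{i,j,k\}=\{1,2,3\}$ and $a,b\in\{0,1\}$. Consider the nonempty $\hat\phi_k$-invariant sets
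\[
U=X_i^a\cap X_j^b,\qquad V=X_i^{1-a}\cap X_j^{1-b},
\]
and the integer-valued function $n_{ij}=\theta_i-\theta_j$ on $U\times V$. It extends continuously to the product of the compact sets $P_i^a\cap P_j^b$ and $P_i^{1-a}\cap P_j^{1-b}$. Hence it is bounded, and only finitely many distinct functions occur among the $n_{ij}(y,\cdot)$ and the $n_{ij}(\cdot,z)$.

By Lemma \ref{lem:angle}, the difference $n_{ij}(\hat\phi_ky,\hat\phi_kz)-n_{ij}(y,z)$ is constant, as the terms $w_{\hat\phi_k}$ cancel. The constant is zero because $n_{ij}$ is bounded. Thus $\hat\phi_k$ permutes the two finite sets of functions above. We can therefore choose $N\geq1$ such that, for all choices of $i,j,k,a,b$,
\begin{equation}\label{eq:periodic}
n_{ij}(\hat\phi_k^Ny,z)=n_{ij}(y,z)=n_{ij}(y,\hat\phi_k^Nz)\qquad\text{on }U\times V.
\end{equation}

For $v\in\{0,1\}^3$ put
\[
x_v=\hat\phi_1^{Nv_1}\hat\phi_2^{Nv_2}\hat\phi_3^{Nv_3}(x)\in X_1^{v_1}\cap X_2^{v_2}\cap X_3^{v_3},
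\]
and let $\bar v=(1,1,1)-v$. By \eqref{eq:periodic}, the integer $n_{ij}(x_v,x_{\bar v})$ depends only on $v_i$ and $v_j$. Call it $m_{ij}(v_i,v_j)$. Since $m_{12}(v_1,v_2)=m_{13}(v_1,0)-m_{23}(v_2,0)$, we have
\[
m_{12}(0,0)+m_{12}(1,1)=m_{12}(0,1)+m_{12}(1,0).
\]
On the other hand, \eqref{eq:flip} gives $m_{12}(1,1)=m_{12}(0,0)$ and $m_{12}(1,0)=m_{12}(0,1)+1$. So the left-hand side is even and the right-hand side is odd.
\end{proof}

\section{Necklaces}\label{sec:necklaces}
Fix $x\in\wt E$ throughout this section. A \emph{bead} is a subsurface of $S$ cut off by one simple closed curve, other than a disk or a once-punctured disk. In each bead we choose a \emph{core}: an incompressible one-holed torus or pair of pants that contains the boundary of the bead.

A \emph{barbell} is the union of the cores of two disjoint beads and a band that joins the beads in their complement. In what follows there are always further beads disjoint from it, so it is incompressible. It supports a wall, because the boundary of either bead separates $S$. The two long edges of a lift of the band lie on distinct sides of the lift of the barbell that contains it.

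\subsection{No point is surrounded}
A \emph{necklace} is a closed disk $D\subset S$ together with disjoint beads $B_a$, $a\in\Z/M$, where $M\geq28$. Each bead meets $D$ in a single boundary arc, and these arcs occur in cyclic order. For integers $a<b<a+M$, let $Z_{ab}$ be the barbell formed from $B_a$, $B_b$ and a band in $D$. We make each of these finitely many barbells into a wall.

Fix a lift $\wt D$, and let $\wt Z_{ab}$ be the lift whose band crosses $\wt D$. One edge of this band faces the boundary arc $[a,b]$, and the other faces $[b,a+M]$. We call the interval $[a,b]$ \emph{light} if $\wt Z_{ab}$ points to the side facing $[b,a+M]$, and \emph{heavy} otherwise. Its \emph{length} is $b-a$. We have:
\begin{enumerate}
\item[(N1)] At least one of $[a,b]$ and $[b,a+M]$ is heavy.
\item[(N2)] If $[a,b]$ is heavy and $a'<a<b<b'<a'+M$, then $[a',b']$ is heavy.
\end{enumerate}
The first holds because a lift points to at most one side, and the second follows from Lemma \ref{lem:consistent}. We say that $\wt D$ \emph{surrounds} $x$ if all intervals of length at most $13$ are light.

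Call $[a,b]$ \emph{critical} if it is heavy and $[a+1,b-1]$ is light. Its \emph{tips} are the pairs $\{a,a+1\}$ and $\{b-1,b\}$.

\begin{lem}\label{lem:critical}
If $\wt D$ surrounds $x$, then there are three critical intervals whose six tips are pairwise disjoint modulo $M$.
\end{lem}
\begin{proof}
Renumber so that $[0,k]$ is a shortest heavy interval. Then $14\leq k\leq M/2$, and by (N1) every interval of length $M-k+1$ is heavy.

Suppose that $[t,u]$ is heavy, and let $b\leq u$ be least such that $[t,b]$ is heavy. Then $[t+2,b-2]$ is light by (N2), so one of $[t,b]$ and $[t+1,b-1]$ is critical. As it has length at least $k$, its tips lie in $[t,t+2]$ and $[t+k-1,u]$. Symmetrically, there is a critical interval with tips in $[t,u-k+1]$ and $[u-2,u]$.

The intervals $[-4,k+1]$ and $[-1,k+4]$ are heavy by (N2), and $[6,M-k+7]$ is heavy because of its length. Apply the first construction to the first and third of them, and the symmetric construction to the second. The resulting tips lie in
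\[
[-4,-2],\ [k-5,k+1];\qquad [-1,5],\ [k+2,k+4];\qquad [6,8],\ [k+5,M-k+7].
\]
Since $k\geq14$, these six ranges are disjoint modulo $M$.
\end{proof}

\begin{prop}\label{prop:necklace}
No lift of a necklace surrounds $x$.
\end{prop}
\begin{proof}
Suppose that $\wt D$ surrounds $x$, and let $[a,b]$ be critical. Let $c$ be a curve that closely encloses $B_a$, $B_{a+1}$ and the arc of $\partial D$ between them. Define $c'$ in the same way for $B_{b-1}$ and $B_b$. Both curves separate $S$.

Regard these four beads as holes in a planar surface. Let $\gamma_{-1}$ and $\gamma_0$ be the parallel arcs along the bands of $Z_{a+1,b-1}$ and $Z_{ab}$, with endpoints free to slide along the holes. Draw them horizontally, with $\gamma_0$ on top. Let $\sigma$ be the product of a counterclockwise half twist of the two left holes and a clockwise half twist of the two right holes. The bottom holes travel to the top along the sides that face each other, so $\sigma(\gamma_{-1})=\gamma_0$ up to isotopy.

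Put $\gamma_j=\sigma^j(\gamma_0)$. Each $\gamma_j$ crosses the region outside $c$ and $c'$ in a single segment, and $\sigma$ is the identity on that region. Applying $\sigma^{j+1}$ to the pair $(\gamma_{-1},\gamma_0)$ shows that, up to isotopy, $\gamma_j$ and $\gamma_{j+1}$ are disjoint, and the segment of $\gamma_{j+1}$ runs parallel to that of $\gamma_j$ and above it. On isotopy classes of arcs, $\sigma^2$ acts as $\tau=(T_cT_{c'}^{-1})^{\pm1}$.

Let $W_j$ be the barbell along $\gamma_j$, and let $\wt W_j$ be its lift with that segment in $\wt D$. Let $H_j^+$ and $H_j^-$ be the sides above and below the band. Up to an isotopy of each consecutive pair,
\[
\wt W_{j+1}\subset H_j^+\qquad\text{and}\qquad\wt W_j\subset H_{j+1}^- .
\]
Let $\tilde\tau$ be the lift of $\tau$ that is the identity on the part of $\wt D$ outside $c$ and $c'$. It carries $(\wt W_j,H_j^\pm)$ to $(\wt W_{j+2},H_{j+2}^\pm)$. Choose $N\geq1$ with $\tau^N$ in $\Gamma$. Make the $W_j$ into walls in a $\tau^N$-equivariant way, keeping the given choices for $j=-1,0$.

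Criticality says that $x\in X(H^+_{-1})$ and $x\notin X(H_0^+)$. If $x\notin X(H_j^+)$, then $x\in X(H_{j+1}^-)$ by Lemma \ref{lem:consistent}, and hence $x\notin X(H_{j+1}^+)$. So $x\in X(H_j^-)$ for all $j\geq1$. With $\tilde\phi=\tilde\tau^{-N}$, equation \eqref{eq:equivariant} gives
\begin{equation}\label{eq:cross}
x\in X(H_{-1}^+)\qquad\text{and}\qquad\hat\phi^{\,n}(x)\in X(H_{-1}^-)\ \text{ for all }n\geq1 .
\end{equation}

Now do this for the three intervals of Lemma \ref{lem:critical}. We obtain maps $\tilde\phi_i$, and we write $\wt Z_i$ for the corresponding lifts $\wt W_{-1}$. Since the tips are disjoint, the six twisting curves are disjoint, and the two curves of each interval miss the barbells $Z_i$ of the other two. Each $\tilde\phi_j$ is the identity on the part of $\wt D$ outside the six curves, and each $\wt Z_i$ meets this part. It follows that the $\tilde\phi_j$ commute and that $\tilde\phi_j$ fixes $\wt Z_i$ for $j\neq i$. Thus \eqref{eq:cross} contradicts Proposition \ref{prop:three}.
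\end{proof}

\subsection{No point is trapped}
Let $Y\subset S$ be a compact connected incompressible subsurface with nonempty boundary and $\chi(Y)<0$. We say that $x$ is \emph{trapped} in a lift $\wt Y$ if every lift of every wall disjoint from $Y$ points to the side containing $\wt Y$.

We say that $Y$ \emph{has room} if it can be cut into a single disk along disjoint arcs in such a way that each component of $S\setminus Y$ contains $56e$ disjoint beads, where $e$ is the number of endpoints of the arcs on the boundary of that component.

\begin{prop}\label{prop:trapped}
If $Y$ has room, then $x$ is not trapped in any lift of $Y$.
\end{prop}
\begin{proof}
Suppose that $x$ is trapped in $\wt Y$. Replace each cutting arc by a stack of $56$ parallel copies. Drag a bead to each of their endpoints through $S\setminus Y$, keeping the beads disjoint. Each copy then determines a barbell. These barbells are pairwise disjoint, and we make them into walls.

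Consider the tree dual to the lifts of all these arcs in $\wt Y$. Its edges correspond to lifts of barbells, and edges with a common vertex come from different barbells. Start at any vertex, and cross an incident edge whenever its barbell points to the side containing the other endpoint. This path cannot backtrack, and it is finite by Lemma \ref{lem:ray}. It stops at a vertex $v$ from which no incident edge points away. By Lemma \ref{lem:consistent} and induction on the distance, no edge of the tree points away from $v$.

We cut $Y$ once inside each stack, either between the 14th and 15th arcs or between the 42nd and 43rd. If $v$ projects to a strip of the stack, we use the cut farther from that strip, taking either one in case of a tie. The result is a disk $D$, which forms a necklace with the beads. Let $\wt D$ be the lift containing the region $v$. Each boundary arc of $\wt D$ created by a cut is separated from $v$ by at least $14$ parallel arcs of its stack.

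Let $[a,b]$ have length at most $13$. If it contains no arc created by a cut, then $Z_{ab}$ can be pushed off $Y$ across $[a,b]$. Since $x$ is trapped, $[a,b]$ is light.

Otherwise $B_a$ and $B_b$ are each among the $13$ beads nearest to one end of such an arc. So $\wt Z_{ab}$ can be placed beyond the 14th barbell from the cut, as seen from $v$, with the two walls disjoint. That barbell does not point away from $v$, so $[a,b]$ is light by Lemma \ref{lem:consistent}. Hence $\wt D$ surrounds $x$, contradicting Proposition \ref{prop:necklace}.
\end{proof}

\section{Proofs of Theorems \ref{thm:kappa}, \ref{thm:classification}, \ref{thm:closed} and \ref{thm:homeo}}\label{sec:proofs}
It remains to find a trapped point. In each proof we assume that a realization exists, so that the previous sections apply. A \emph{decomposition} of $S$ is an admissible family of walls whose complement is a union of annuli, each joining two different walls.

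\begin{lem}\label{lem:sink}
Given a decomposition and a point $x\in\wt E$, there are two adjacent walls with the following property. If $Y\neq S$ is a connected union of finitely many walls of the decomposition, including these two, and of the annuli between them, then $x$ is trapped in a lift of $Y$.
\end{lem}
\begin{proof}
The lifts of the walls are the vertices of a tree, and the sides of a lift correspond to its neighbors. Each vertex points to at most one neighbor. By Lemma \ref{lem:ray}, following these arrows leads either to a vertex with no arrow or to two neighbors that point to each other. In the first case every neighbor points to that vertex, by Lemma \ref{lem:consistent}. So in both cases there is an edge that no arrow leaves. We take the two walls at its ends. By Lemma \ref{lem:consistent} and induction, all other vertices point toward this edge.

Let $\wt Y$ be the lift containing the edge. No arrow leaves the subtree determined by $\wt Y$. Let $\wt Z$ be a lift of a wall disjoint from $Y$. It lies in a side of $\wt Y$, which is also a side of some vertex of the subtree. That vertex does not point to this side, so $\wt Z$ points toward $\wt Y$ by Lemma \ref{lem:consistent}.
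\end{proof}

\subsection{Closed surfaces}
\begin{proof}[Proof of Theorem \ref{thm:closed}]
Decompose $S_g$ into a cyclic chain of $g-1$ two-holed tori. Each contains a curve cutting off a handle, so each supports a wall. By Lemma \ref{lem:sink}, any $x\in\wt E$ is trapped in a lift of the union $Y$ of two adjacent pieces.

Since $\chi(Y)=-4$, five arcs cut $Y$ into a disk, and they have ten endpoints. The complement of $Y$ is connected and contains $g-3\geq560$ disjoint one-holed tori. So $Y$ has room, contradicting Proposition \ref{prop:trapped}.
\end{proof}

\subsection{Infinite-type surfaces}
\begin{proof}[Proof of Theorem \ref{thm:classification}]
Clearly (2) implies (1), and (3) implies (2) by Proposition \ref{prop:cusp}. Suppose that (1) holds and that $S$ has no isolated planar end. By Theorem \ref{thm:closed}, $S$ is not closed. So it has infinite type and admits a locally finite decomposition into compact pairs of pants.

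Partition the vertices of the dual graph into finite connected sets with at least two elements. For instance, take a maximal matching and attach each unmatched vertex to a neighbor. Each set determines a compact subsurface, which supports a wall because $\Gamma$ has finite index. After shrinking these subsurfaces slightly we have a decomposition.

In Lemma \ref{lem:sink} we may take $Y$ such that no component of $S\setminus Y$ has compact closure. As there are no isolated planar ends, each component has infinite genus or infinitely many ends. It therefore contains arbitrarily many disjoint beads. So $Y$ has room, contradicting Proposition \ref{prop:trapped}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kappa}]
Let $E=\widehat\Sigma\setminus\Sigma$, which is nonempty. Homeomorphisms and isotopies of $\Sigma$ extend to $\widehat\Sigma$ (see \cite[Section 2.3]{BJM}), and the extended isotopies are stationary on the totally disconnected set $E$. Hence $\kappa$ factors through $\Map(\widehat\Sigma;E)$, and a section of $\kappa$ gives a realization on $E$. The surface $\widehat\Sigma$ has genus $g$ and no planar ends, so Theorem \ref{thm:classification} rules this out.
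\end{proof}

\subsection{Realization by homeomorphisms}
\begin{proof}[Proof of Theorem \ref{thm:homeo}]
A lift to $\Homeo(S)$ is a realization on $E=S$. An infinite-type surface contains arbitrarily many disjoint beads. So there is a four-holed sphere $Y\subset S$ with four complementary components, each containing at least $336$ disjoint beads. Then $Y$ has room and supports a wall.

Fix a lift $\wt Y$, and suppose that the sets $X(H)$, for $H$ a side of $\wt Y$, cover $\D$. By (W1) and the continuity of $\pi^\pm$ they are then open. As they are disjoint, one of them is all of $\D$. This is impossible, since some deck transformation preserving $\wt Y$ moves that side to another.

Thus there is $x\in\D$ for which $\wt Y$ points to no side. By Lemma \ref{lem:consistent}, $x$ is trapped in $\wt Y$, contradicting Proposition \ref{prop:trapped}. For the last assertion, note that a finite index subgroup of $\Map_\ast(S)$ is an ample subgroup of $\Map(S\setminus\{\ast\})$.
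\end{proof}

\appendix
\section{Realizations near isolated planar ends}\label{sec:appendix}
The construction below blows up the action on the circle at infinity, in the manner of Denjoy. Calegari and Chen \cite{CC21} use a similar device to embed circularly orderable groups in big mapping class groups.

\begin{prop}\label{prop:cusp}
If $S$ has nonabelian fundamental group and an isolated planar end, then $\Map(S)$ is realized on a closed set consisting of one Cantor set around each such end.
\end{prop}
\begin{proof}
The isolated planar ends are the cusps of the metric. Choose a locally finite family of disjoint closed horocyclic neighborhoods of them. For each parabolic fixed point $\xi\in\partial\D$, let $K_\xi$ be the ordered set obtained from the line $\partial\D\setminus\{\xi\}$ by doubling every other parabolic fixed point. These points are countable and dense. So $K_\xi$ embeds, preserving the order, as a closed, perfect, nowhere dense subset of the chosen horocycle at $\xi$. We choose these embeddings equivariantly under the deck group. Their images form the preimage $\wt E$ of a set $E$ as in the statement.

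The boundary extension of a lift of a homeomorphism permutes the parabolic fixed points and preserves the cyclic order. It therefore induces a bijection of $\wt E$. Let $G$ be the group of homeomorphisms of $S$ that preserve the union of the cusp neighborhoods, and whose lifts act on $\wt E$ by these induced bijections.

Every mapping class has a representative preserving the cusp neighborhoods. Equivariant increasing maps between horocycles form a convex set, so an isotopy in collars of the horocycles moves this representative into $G$. Thus $G\to\Map(S)$ is onto.

Let $h$ be in its kernel. The lift of $h$ that commutes with the deck group fixes $\wt E$ pointwise. After an isotopy relative to $E$, it fixes the chosen horocycles pointwise. On the cusp neighborhoods, $h$ is then isotopic to the identity relative to the boundary, by the Alexander trick. On the rest of $S$ it is homotopic to the identity relative to the boundary, and hence isotopic to it relative to the boundary; see \cite{Eps} and \cite[Section 4]{CC15}. So $h$ is trivial in $\Map(S;E)$, and $G\to\Map(S;E)$ descends to a section.
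\end{proof}

\end{document}
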